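\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sous}{\backslash}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ad}{ad}

\title[Andr\'e-Pink-Zannier, Mordell-Lang and Bogomolov]{A common generalisation of the Andr\'e-Pink-Zannier, Mordell-Lang and Bogomolov conjectures over $S$-isogeny classes}
\author{Claude}
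\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove ``Mordell-Lang plus Bogomolov'' in the universal abelian variety, over the $S$-isogeny class of an arbitrary abelian variety over $\Qb$, where $S$ is any finite set of primes. More strongly, we determine the subvarieties which contain a dense set of points at bounded N\'eron-Tate distance from the orbit of a group of finite rank. When the monodromy is simple, we bound this distance below by a multiple of the height of the fibre. We assume nothing on the dimension or the degeneracy of the subvariety, and we do not assume the Mumford-Tate conjecture.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Richard and Yafaev \cite{RY} proposed their hybrid conjecture as the counterpart of the Mordell-Lang conjecture for Shimura varieties, and suggested extending it to mixed Shimura varieties. They proved it in abelian type \cite{RY-heights}. Building on \cite{RY-mixed}, Richard \cite{R} has now treated the universal abelian variety over $\Qb$. These statements are cases of the Zilber-Pink conjecture, and they concern points lying \emph{exactly} on an orbit.

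In a fixed abelian variety more is known. Poonen \cite{Po} and Zhang \cite{Zh2} showed that Mordell-Lang remains true for points of small N\'eron-Tate distance to a group of finite rank. Their theorem contains the Bogomolov conjecture. It is not a statement of Zilber-Pink type, because a point of small height need not lie on any proper special subvariety.

We prove the corresponding theorem in the universal abelian variety, with the fibre ranging over the $S$-isogeny class of a given abelian variety. In the directions in which the abelian variety moves, it turns out that ``small'' can be weakened to ``bounded''. The restriction to a finite set $S$ of primes is essential to our method. We do not obtain the result for a whole isogeny class or a whole hybrid orbit (see \S\ref{sec:rel}).

\addtocontents{toc}{\protect\setcounter{tocdepth}{0}}
\section*{Contents of the article}
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

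Section \ref{sec:ws} fixes terminology and \S\ref{sec:main} states the results, Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. The main theorems we quote are collected in \S\ref{sec:quoted}.

In \S\ref{sec:ultra} we replace a Zariski generic sequence by a single point $(s,Q)$ with coordinates in an ultrapower of $\Qb$. In \S\ref{sec:galois} we construct a group of Galois automorphisms, isomorphic to $\Z[1/\ell]$, which moves $s$ along Hecke correspondences. We deduce in \S\ref{sec:indep} that $s$ is algebraically independent from all numbers of negligible height.

The main proof is in \S\ref{sec:proof}. A height inequality forces the conjugates of $Q$ under our group to span a module of finite rank. Kummer theory shows that this only happens for the expected subvarieties. Section \ref{sec:rel} discusses earlier work.

\section{Weakly special and generically special subvarieties}\label{sec:ws}

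Let $\bA$ be the connected moduli space over $\Qb$ of principally polarised abelian varieties of dimension $g$ with a full level structure of level at least $3$. Let $\pi:\cA\to\bA$ be the universal family. We fix a Weil height $h\geq1$ on $\bA$, attached to an ample line bundle on the Satake compactification. We also fix the fibrewise N\'eron-Tate height $\hat h$ attached to a symmetric relatively ample line bundle on $\cA$. Subvarieties are closed and irreducible. For weakly special subvarieties and generalised Hecke orbits in pure Shimura varieties we follow \cite[\S\S2--3]{RY}.

\begin{definition}[cf.\ \cite{GH1}]
Let $V\subseteq\cA$ be a subvariety and let $\bar\eta$ be a geometric generic point of $\pi(V)$. We call $V$ \emph{generically special} if one, and hence every, irreducible component of $V_{\bar\eta}$ has the form
\[
\zeta+B'+\lambda(Y_{\bar\eta}).
\]
Here $\zeta$ is a torsion point and $B'$ an abelian subvariety of $\cA_{\bar\eta}$, while $Y$ is a subvariety of an abelian variety $B_0$ over $\Qb$ and $\lambda:B_{0,\bar\eta}\to\cA_{\bar\eta}$ is a homomorphism.

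We call $V$ \emph{weakly special} if in addition $\pi(V)$ is weakly special and $Y$ can be taken to be a point.
\end{definition}

\subsection*{Fields of definition}
We use the following standard facts, in characteristic zero, without further comment. Homomorphisms and algebraic subgroups of abelian varieties over an algebraically closed field are unchanged by extending the field. Homomorphisms are defined over any field over which the two varieties and their $3$-torsion points are defined. An abelian variety has finitely many polarisations of a given degree, up to automorphism.

It follows that a pair $(C,P)$, with $C$ an abelian variety and $P\in C$, has a smallest algebraically closed field of definition $\kappa(C,P)$. This is the algebraic closure of the field generated by any moduli point of the pair, and it is invariant under isogenies. We say that $P$ \emph{generates} $C$ if it lies in no proper algebraic subgroup. A \emph{factor} of $C$ means a non-zero isogeny factor. An \emph{$\ell$-quasi-isogeny} is an isomorphism in the category in which the groups $\Hom$ are tensored with $\Z[1/\ell]$.

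\subsection*{The factors of a weakly special subvariety}
Let $Z_0\subseteq\bA$ be weakly special, of positive dimension and defined over $\Qb$. Put $\Lambda=\Z^{2g}$. By \cite{Mo}, $Z_0$ is the image of an orbit $X$ of $G(\R)^+$, where $G\leq Sp(\Lambda_\Q)$ is its connected algebraic monodromy group. This group is semisimple and normal in the generic Mumford-Tate group $G'$ of $Z_0$.

Let $G_j$, for $j\in J_0$, be the $\Q$-simple factors of $G$, with Lie algebras $\fg_j$. Then $X=\prod X_j$, where $X_j$ is a $G_j(\R)^+$-conjugacy class of Hodge structures on $\fg_j$. Put $L_j=\fg_j\cap\End(\Lambda)$. Let $\Gamma_j\leq G_j^{ad}(\Q)^+$ consist of the elements which preserve $L_j$ and act trivially on $L_j/3L_j$. Then $Z_j=\Gamma_j\sous X_j$ is a Shimura variety of abelian type and positive dimension. For a small enough arithmetic subgroup $\Gamma\leq G(\Q)$ and $Z=\Gamma\sous X$, we have morphisms over $\Qb$
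\begin{equation}\label{eq:Z}
\bA\longleftarrow Z\longrightarrow\prod_{j\in J_0}Z_j .
\end{equation}
The left one is finite and unramified, with image $Z_0$. The right one is finite \'etale.

Let $\cH_j$ be the group of automorphisms of the $\Q$-Lie algebra $\fg_j$ which preserve $X_j$. For $\alpha\in\cH_j$, let $T_\alpha\subseteq Z_j\times Z_j$ be the image of $y\mapsto(y,\alpha^{-1}y)$. This is a special subvariety, hence defined over $\Qb$. It is birational to $(\Gamma_j\cap\alpha\Gamma_j\alpha^{-1})\sous X_j$.

Elements of $\cH_j$ preserve the Killing form, so they have determinant $\pm1$. The stabiliser of $L_j$ in $\cH_j$ contains $\Gamma_j$ with finite index. Hence, for each $n\geq 1$,
\begin{equation}\label{eq:cosets}
\{\alpha\in\cH_j: n\alpha L_j\subseteq L_j\}\text{ is a finite union of cosets }\alpha\Gamma_j.
\end{equation}
We write $\|\cdot\|_\ell$ for the operator norm with respect to $L_j\otimes\Z_\ell$.

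\begin{lemma}\label{lem:orbit}
Let $\Delta$ be a compact open subgroup of $G_j^{ad}(\Q_\ell)$. The size of the $\Delta$-orbit of the lattice $\alpha L_j\otimes\Z_\ell$ tends to infinity with $\|\alpha\|_\ell$.
\end{lemma}
\begin{proof}
The group $\Delta$ has finitely many open subgroups of each index. So lattices whose orbits have bounded size are stable under one open subgroup, and hence under the $\Z_\ell$-algebra it generates. This algebra contains $\ell^c\ad(L_j)$ for some $c$. Thus $\ad(\ell^c\alpha^{-1}L_j)$ preserves $L_j\otimes\Z_\ell$. This bounds $\|\alpha^{-1}\|_\ell$, and therefore $\|\alpha\|_\ell$.
\end{proof}

\section{Thickened orbits and the main results}\label{sec:main}

We fix an abelian variety $A$ of dimension $g$ over $\Qb$, a finite set $S$ of primes, and a subgroup $\Xi\leq A(\Qb)$ of finite rank. An \emph{$S$-isogeny} is an isogeny whose degree has all its prime factors in $S$. It need not respect polarisations.

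\begin{definition}
Let $\Sigma$ be the set of $s\in\bA(\Qb)$ for which there is an $S$-isogeny $A\to\cA_s$. For $s\in\Sigma$, let $\Xi_s\leq\cA_s(\Qb)$ be generated by the groups $f(\Xi)$ with $f\in\Hom(A,\cA_s)$. For $Q\in\cA_s(\Qb)$ put
\[
\delta(Q)=\inf_{\xi\in\Xi_s}\hat h(Q-\xi).
\]
For $H>0$, the \emph{thickened orbit} is
\[
\Sigma_H=\{Q\in\cA(\Qb):\pi(Q)\in\Sigma,\ \delta(Q)\leq H\}.
\]
\end{definition}

\begin{theorem}\label{thm:A}
Let $V\subseteq\cA$ be a subvariety over $\Qb$.
\begin{enumerate}
\item If $V\cap\Sigma_H$ is Zariski dense in $V$ for some $H$, then $\pi(V)$ is weakly special and $V$ is generically special.
\item If $V\cap\Sigma_H$ is Zariski dense in $V$ for every $H>0$, then $V$ is weakly special.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
Let $V\subseteq\cA$ be a subvariety over $\Qb$ which is not generically special. Assume that the connected algebraic monodromy group of $\pi(V)$ is almost $\Q$-simple, as when $\pi(V)=\bA$. Then there are $c>0$ and a dense open subset $U\subseteq V$ such that
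\[
\delta(Q)\geq c\cdot h(\pi(Q))\quad\text{for all }Q\in U(\Qb)\text{ with }\pi(Q)\in\Sigma .
\]
\end{theorem}

On the way we prove the following result about products.

\begin{theorem}\label{thm:C}
Let $Y$ be a projective variety over $\Qb$ and let $\Omega\subseteq Y(\Qb)$. Assume either that $\Omega$ has bounded height, or that $Y$ is an abelian variety and $\Omega$ lies at bounded N\'eron-Tate distance from a subgroup of finite rank. If a subvariety $V\subseteq\bA\times Y$ meets $\Sigma\times\Omega$ in a Zariski dense set, then $V=Z_0\times Y'$ with $Z_0$ weakly special.
\end{theorem}

\subsubsection*{Remarks}
\begin{enumerate}
\item For $V$ in the zero section, Theorem \ref{thm:A}(2) is the Andr\'e-Pink-Zannier conjecture for $\Sigma$. For $V$ in a fibre, it is the theorem of Poonen and Zhang. We use both in the proof.
\item Theorem \ref{thm:A}(1) is optimal. Suppose $V$ is generically special and $\Sigma$ is dense in $\pi(V)$. Then $V\cap\Sigma_H$ is dense for large $H$, since $Y$ has a dense set of points of bounded height.
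\item For $\Xi=0$, Theorem \ref{thm:B} has the shape of the inequality of Dimitrov, Gao and Habegger (Theorem \ref{thm:DGH} below). Their inequality requires $V$ to be non-degenerate, which forces $\dim V\leq g$. Ours holds only above $\Sigma$, but it applies in every dimension. For instance, it covers every $V\neq\cA$ which dominates $\bA$ and is not a torsion multisection.
\end{enumerate}

Enlarging $\Xi$ only strengthens the statements. From now on $\Xi$ is the division group of a finitely generated $\End(A)$-module $\Xi_0\leq A(\Qb)$. Then $\Xi_s=\phi(\Xi)$ for every isogeny $\phi:A\to\cA_s$.

\section{Results on orbits, heights and monodromy}\label{sec:quoted}

\begin{theorem}[Richard-Yafaev \cite{APZ}]\label{thm:APZ}
In a Shimura variety of abelian type, the Zariski closure of any subset of the generalised Hecke orbit of a complex point is a finite union of weakly special subvarieties.
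\end{theorem}
This applies to subsets of $\Sigma$, by \cite[\S3]{RY}.

\begin{theorem}[Poonen \cite{Po}, Zhang \cite{Zh2}]\label{thm:PZ}
Let $Y$ be a subvariety of an abelian variety over $\Qb$, and let $\Xi'$ be a subgroup of finite rank. Suppose that for every $\varepsilon>0$ the points of $Y$ at N\'eron-Tate distance at most $\varepsilon$ from $\Xi'$ are Zariski dense. Then $Y$ is a translate of an abelian subvariety.
\end{theorem}

\begin{theorem}[Kisin-Mocz \cite{KM}, see also \cite{Lin}]\label{thm:KM}
If an abelian variety over $\Qb$ satisfies the Mumford-Tate conjecture, then its isogeny class contains only finitely many isomorphism classes of bounded Faltings height.
\end{theorem}
We apply this only to an auxiliary abelian variety, never to $A$.

A subvariety $W$ of a universal abelian variety is \emph{non-degenerate} if the Betti map has real rank $2\dim W$ at some smooth point of $W$, and \emph{degenerate} otherwise. We need only the next two facts about this notion.

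\begin{theorem}[{\cite[Th.~1.6]{DGH}}]\label{thm:DGH}
If $W$ is non-degenerate and defined over $\Qb$, then there are $c_1>0$ and $c_2$ such that $\hat h\geq c_1\,h\circ\pi-c_2$ on the algebraic points of a dense open subset of $W$.
\end{theorem}

\begin{theorem}[{Gao \cite[Th.~1.1]{Gao}}]\label{thm:Gao}
Let $(C,P)$ be the geometric generic point of a degenerate subvariety $W$ defined over $\Qb$, and assume that $P$ generates $C$. Then there is an abelian subvariety $C_1\leq C$ such that
\[
\trdeg_{\Qb}\kappa(C/C_1,P\bmod C_1)<\dim W-\dim C_1 .
\]
\end{theorem}

We also use the following facts on monodromy over a smooth complex variety. For the first two see \cite[Th.~1, Th.~2, Prop.~1]{An}.
\begin{itemize}
\item[(M1)] The connected algebraic monodromy group of a polarised variation of $\Z$-Hodge structures is semisimple and normal in the generic Mumford-Tate group. It is non-trivial if the period map is not constant.
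\item[(M2)] Suppose that an abelian scheme has no isotrivial factor and that a section generates its generic fibre. Then the algebraic monodromy group of the associated $1$-motive has the whole of $H_1$ as its unipotent radical.
\item[(M3)] If a subgroup of $GL_n(\Z)$ has a Zariski closure with perfect Lie algebra, then its $\ell$-adic closure is open in the $\Q_\ell$-points of the Zariski closure.
\end{itemize}
The last one is Chevalley's theorem that a linear Lie algebra contains the derived algebra of its algebraic hull.

\section{Generic sequences as points of an ultrapower}\label{sec:ultra}

Fix a non-principal ultrafilter on $\mathbb N$ and let $k$ be the corresponding ultrapower of $\Qb$. This field is algebraically closed and has the cardinality of $\C$. We fix a $\Qb$-isomorphism $k\simeq\C$, so that Hodge theory applies to varieties over subfields of $k$. For a subfield $L\subseteq k$ we write $\ol L$ for its algebraic closure in $k$, and $L^{ab}$ for its maximal abelian extension. The \emph{locus} of a $k$-point over $L$ is the smallest subvariety over $\ol L$ containing it, and the point is \emph{generic} in its locus.

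An \emph{internal} object is the class of a sequence of ordinary objects. Heights of $k$-points are internal real numbers. Such a number is \emph{finite} if it is bounded by an ordinary real number, and \emph{infinite} otherwise. Every abelian variety, point or homomorphism over $k$ is represented by a sequence. Conversely, an internal homomorphism between polarised abelian varieties over $k$ is a $k$-homomorphism as soon as its graph has finite degree. Unless we say ``internal'', homomorphisms and torsion points are meant in the ordinary sense over $k$.

A Zariski dense set of algebraic points of a variety contains a sequence which eventually leaves every proper closed subset defined over $\Qb$. Such a sequence gives a $k$-point which is generic over $\Qb$.

\subsection*{Setting}
Until the end of \S\ref{sec:proof}, $s\in\bA(k)$ is represented by a sequence in $\Sigma$. We write $B=\cA_s$ and choose an internal $S$-isogeny $\phi:A\to B$. The locus $Z_0$ of $s$ over $\Qb$ is weakly special by Theorem \ref{thm:APZ}.

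If $Z_0$ is a point, Theorems \ref{thm:A}(1) and \ref{thm:C} are trivial, Theorem \ref{thm:A}(2) is Theorem \ref{thm:PZ}, and Theorem \ref{thm:B} does not apply. So we assume $\dim Z_0>0$ and use the notation of \S\ref{sec:ws}. We lift $s$ to $Z(k)$, and further to an internal point $x=(x_j)$ of $X$. We write $s_j$ for the image of $s$ in $Z_j$ and put $s_J=(s_j)_{j\in J}$. Each $s_J$ is generic over $\Qb$ in $Z_J=\prod_{j\in J}Z_j$. In particular it is Hodge generic as a complex point.

Let $K$ be a number field with the following properties. It may be enlarged at will.
\begin{itemize}
\item The variety $A$, a polarisation of it, its endomorphisms, the points of $\Xi_0$, the family $\cA$ and the diagram \eqref{eq:Z} are defined over $K$.
\item The representation $\rho$ of $\Gal(\Qb/K)$ on the adelic Tate module of $A$ has values in the Mumford-Tate group of $A$. This can be arranged by Deligne's theorem \cite{De}.
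\item For $\ell\in S$, the component $\rho_\ell$ is trivial modulo $\ell^2$.
\end{itemize}
Let $\mathcal G$ be the ultrapower of $\Gal(\Qb/K)$. It acts on $k$, preserves heights, and fixes the ultrapower ${}^*K$ of $K$.

\section{Galois automorphisms which act as Hecke operators}\label{sec:galois}

The lift $x$ identifies $H_1(B,\Z)$ with $\Lambda$. For $\sigma\in\mathcal G$ put $\rho_s(\sigma)=\phi\rho(\sigma)\phi^{-1}$. This is an internal adelic point of $G'$, so it acts on each $\fg_j$ by conjugation.

\begin{lemma}\label{lem:conj}
For $\sigma\in\mathcal G$ and $j\in J_0$, there is an internal $\alpha\in\cH_j$ such that $\sigma s_j$ is the image of $\alpha^{-1}x_j$ and
\[
\alpha(L_j\otimes\widehat\Z)=\rho_s(\sigma)(L_j\otimes\widehat\Z).
\]
\end{lemma}
\begin{proof}
We argue term by term, so we may treat $s$ and $\sigma$ as ordinary. Lift $\sigma s$ to $x'\in X$. The quasi-isogeny $\phi\circ(\sigma\phi)^{-1}$ gives $\alpha\in GL(\Lambda_\Q)$ with $\alpha x'=x$. The isomorphism induced by $\sigma$ between the Tate modules of $B$ and $\sigma B$ gives $\beta\in GL(\Lambda\otimes\widehat\Z)$. We have $\alpha\beta=\rho_s(\sigma)$.

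Consider the connected component through $s$ of the fibre of $Z\to\prod_{i\neq j}Z_i$. For any prime $p$, its geometric $p$-adic monodromy has Lie algebra $\fg_j\otimes\Q_p$. Since $\sigma$ carries this component to the one through $\sigma s$, the element $\beta$ normalises $\fg_j\otimes\Q_p$. It therefore preserves $L_j\otimes\widehat\Z$. So $\alpha$ normalises $\fg_j$, and it preserves $X_j$ because it maps $x'_j$ to $x_j$. The induced automorphism of $\fg_j$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:unbounded}
For each $j\in J_0$ there are $\ell\in S$ and $\sigma\in\mathcal G$ such that $\rho_s(\sigma)$ has infinite norm on $L_j\otimes\Z_\ell$.
\end{lemma}
\begin{proof}
Suppose not. Choosing $\sigma$ to maximise the norm term by term, we see that these norms have a common finite bound. At primes outside $S$, the element $\rho_s(\sigma)$ preserves $L_j$, because $\phi$ is an $S$-isogeny. By Lemma \ref{lem:conj} and \eqref{eq:cosets}, $s_j$ is represented by points of bounded degree over $K$.

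Spread out \eqref{eq:Z} over a ring of $S'$-integers, with $S'$ finite and large. The points of $\Sigma$ are $S'$-integral and are defined over fields unramified outside $S'$. The same holds for their lifts to $Z$, which is finite and unramified over $\bA$, and so for the images of these lifts in $Z_j$. By Hermite's theorem, $s_j$ is represented by integral points over one number field.

A fibre of $Z\to\prod_{i\neq j}Z_i$ is finite \'etale over $Z_j$ and finite over $\bA$. By the Chevalley-Weil theorem and Faltings' theorem \cite{Fa}, $Z_j$ has only finitely many such integral points. Thus $s_j\in Z_j(\Qb)$, which contradicts its genericity.
\end{proof}

\begin{proposition}\label{prop:tau}
Let $J\subseteq J_0$ be non-empty. Let $C$ be an abelian variety over $\ol{\Qb(s_J)}$, possibly zero. Let $q:B\to C$ be a surjective homomorphism, and put $\psi=q\circ\phi$. Then there are a prime $\ell\in S$, a non-empty subset $I\subseteq J$ and a homomorphism $t\mapsto\tau_t$ from $\Z[1/\ell]$ to $\mathcal G$ with the following properties.
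\begin{enumerate}
\item For $j\in J$, the point $\tau_ts_j$ is the image of $\alpha_{t,j}^{-1}x_j$, for an ordinary $\alpha_{t,j}\in\cH_j$ preserving $L_j[1/\ell]$. In particular $(s_j,\tau_ts_j)$ is generic in $T_{\alpha_{t,j}}$.
\item For $j\in I$ we have $\|\alpha_{t,j}\|_\ell\to\infty$ as $|t|_\ell\to\infty$. For $j\in J\smallsetminus I$, the points $\tau_ts_j$ form a finite set.
\item There are $\ell$-quasi-isogenies $\iota_t:\tau_tC\to C$ over $k$ with $\iota_t\circ\tau_t\psi=\psi$. They satisfy
\[
\iota_{t+t'}=\iota_t\circ\tau_t\iota_{t'},\qquad \iota_t\circ\tau_tf=f\circ\iota_t\quad(f\in\End(C)).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Take $\ell$ and $\sigma$ from Lemma \ref{lem:unbounded} for some $j\in J$. Replace $\sigma$, term by term, by its $\ell$-component in the procyclic group it generates. This leaves $\rho_\ell(\sigma)$ unchanged and makes $\rho_p(\sigma)$ trivial for the other primes $p\in S$.

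Every abelian subvariety of $A$ is defined over $K$. So $\rho_\ell(\sigma)$ acts on the rational Tate module $V_\ell C$ through $\psi$. Let $N_0$ be the action of $\log\rho_\ell(\sigma)$ on the space spanned by the lattice
\[
T_\ell C\oplus\bigoplus_{j\in J}L_j\otimes\Z_\ell .
\]
Its eigenvalues are divisible by $\ell^2$. If $N_0$ had finite norm, then so would $\exp N_0$, by Cayley-Hamilton. Hence $\|N_0\|=\ell^a$ with $a$ an infinite integer. We define
\[
\tau_t=\sigma^{t\ell^a}\qquad(t\in\Z[1/\ell]).
\]
The exponent is an internal integer divisible by every ordinary power of $\ell$. In particular $\tau_t$ fixes $\Qb$ pointwise.

In a basis of the lattice, $\ell^aN_0$ has norm $1$ and infinitesimal eigenvalues. It is therefore infinitely close to an ordinary non-zero nilpotent matrix $N=(N_C,(N_j)_{j\in J})$. The action of $\tau_t$ is $\exp(t\ell^aN_0)$, which is infinitely close to $\exp(tN)$. Put $I=\{j\in J:N_j\neq0\}$. Then (1) and (2) follow from Lemma \ref{lem:conj} and \eqref{eq:cosets}.

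We turn to (3). The kernels of $\psi$ and $\tau_t\psi$ have the same identity component. So there is a unique internal quasi-isogeny $\iota_t$ with $\iota_t\circ\tau_t\psi=\psi$. For every prime $p$ it maps $T_p(\tau_tC)$ onto $\rho_p(\tau_t)T_pC$.

For $p\neq\ell$ this lattice is $T_pC$. This is clear for $p\in S$. For $p\notin S$, the index of $\psi(T_pA)$ in $T_pC$ divides a fixed ordinary integer $n$, and $\tau_t$ fixes $A[n]$. For $p=\ell$, the lattice is at finite distance from $T_\ell C$.

Moreover $\iota_t$ pulls a polarisation of $C$ back to its conjugate by $\tau_t$, because $\Gal(\Qb/K)$ fixes the N\'eron-Severi group of $A$. Thus, for some ordinary $m$, the map $\ell^m\iota_t$ is an isogeny whose graph has finite degree. So $\iota_t$ is an $\ell$-quasi-isogeny over $k$. The first identity follows from uniqueness. For the second, write $f\psi=\psi f'$ with $f'$ an internal element of $\End(A)\otimes\Q$, and note that $\tau_t$ fixes $f'$.

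It remains to show that $I\neq\emptyset$. Otherwise $N_C\neq0$, and the orbit of $s_J$ under the $\tau_t$ is finite. We may take $C$ to be the fibre of a universal family with level $3$ structure at a point algebraic over $\Qb(s_J)$. That point also has a finite orbit. For $t$ in its stabiliser $m\Z[1/\ell]$ we have $\tau_tC=C$, and $\tau_t$ fixes $\End(C)$. By (3), $t\mapsto\iota_t$ is then a homomorphism into the units of the centre of $\End(C)\otimes\Q$. An $\ell$-divisible subgroup of the multiplicative group of a number field is finite. Hence $\exp(tN_C)$ is bounded, which contradicts $N_C\neq0$.
\end{proof}

\begin{lemma}\label{lem:degree}
In the situation of Proposition \ref{prop:tau}, let $i\in I$. Let $F\subseteq k$ be algebraically closed, with $s_i\notin Z_i(F)$. Let $L\subseteq k$ be finitely generated over $F$ and contain the coordinates of $s_i$. Then the degree of $\tau_ts_i$ over $L^{ab}$ tends to infinity with $|t|_\ell$.
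\end{lemma}
\begin{proof}
A smooth model of $L/F$ maps non-constantly to $Z_i$, and its image contains a Hodge generic point. By (M1) its monodromy is Zariski dense in $G_i^{ad}$. By (M3), $\Gal(\ol L/L)$ acts on $L_i\otimes\Z_\ell$ through an open subgroup of $G_i^{ad}(\Q_\ell)$. The image $\Delta$ of $\Gal(\ol L/L^{ab})$ is the closed commutator subgroup of that group, so it is open too.

Put $\alpha=\alpha_{t,i}$. The generic point $(s_i,\tau_ts_i)$ of $T_\alpha$ is a point above $s_i$ in the \'etale cover $(\Gamma_i\cap\alpha\Gamma_i\alpha^{-1})\sous X_i$. Its degree over $L^{ab}$ is therefore at least the size of the $\Delta$-orbit of $\gamma\alpha L_i\otimes\Z_\ell$, for some $\gamma\in\Gamma_i$. Now apply Lemma \ref{lem:orbit}.
\end{proof}

\section{Independence from numbers of negligible height}\label{sec:indep}

We give each $Z_j$ a Weil height $h\geq1$, defined over $K$ and attached to the canonical ample bundle of its Baily-Borel compactification.

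\begin{proposition}\label{prop:northcott}
For every $j\in J_0$, the height $h(s_j)$ is infinite.
\end{proposition}
\begin{proof}
Suppose it is finite. Apply Proposition \ref{prop:tau} with $J=\{j\}$ and $C=0$. The image of $G_j(\Z[1/\ell])$ has finite index in the group of Lie automorphisms of $L_j[1/\ell]$. So we can fix $t_0$ and let $|t|_\ell\to\infty$ along a sequence for which $\alpha=\alpha_{t_0,j}^{-1}\alpha_{t,j}$ comes from $G_j(\Q)$. The point $(\tau_{t_0}s_j,\tau_ts_j)$ is generic in $T_\alpha$, and both its coordinates have height $h(s_j)$. Thus $\|\alpha\|_\ell\to\infty$ while the essential minimum of $T_\alpha$ stays bounded. We show that this is impossible.

Let $\Gamma'$ be the image of $\Gamma\cap G_j(\Q)$ in $\Gamma_j$, and put $Z'=\Gamma'\sous X_j$. The corresponding $T'_\alpha\subseteq Z'\times Z'$ also have bounded essential minimum. Their degrees $d_\alpha=[\Gamma':\Gamma'\cap\alpha\Gamma'\alpha^{-1}]$ over $Z'$ tend to infinity, by Lemma \ref{lem:orbit} and (M3).

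Choose special points in the other factors of the Shimura datum of $G'$. This gives a finite map from $Z'$ onto a special subvariety of $\bA$. By \cite{No}, there is a Hodge generic point $y\in Z'(\Qb)$ whose abelian variety satisfies the Mumford-Tate conjecture. The set $T'_\alpha(y)$ has $d_\alpha$ distinct elements, because no non-trivial element of $G_j^{ad}(\Q)$ fixes a Hodge generic point. All of them are isogenous to $y$. Theorem \ref{thm:KM} therefore gives
\begin{equation}\label{eq:average}
\frac1{d_\alpha}\sum_{y'\in T'_\alpha(y)}h(y')\longrightarrow\infty .
\end{equation}

On the other hand, let $n=\dim Z'$. Embed the Baily-Borel compactification of $Z'$ by a power $M$ of its canonical ample bundle, and give $M$ the Fubini-Study metric and the standard model. Let $\ol M_1,\ol M_2$ be its two pull-backs to the normalisation of the closure of $T'_\alpha$. They are arithmetically nef. Their underlying line bundles are isomorphic, so all their geometric intersection numbers are $O(d_\alpha)$. By nefness and Zhang's inequality on the essential minimum \cite[Th.~5.2]{Zh1},
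\[
\ol M_1^{\,n}\cdot\ol M_2\leq(\ol M_1+\ol M_2)^{n+1}=O(d_\alpha).
\]
Fix $n$ sections of $M$ whose common zero set is finite and contains $y$. By the arithmetic B\'ezout inequality \cite{BGS}, the zero-cycle cut out by their pull-backs under the first projection has $\ol M_2$-height at most $\ol M_1^{\,n}\cdot\ol M_2+O(d_\alpha)$. This cycle contains $\{y\}\times T'_\alpha(y)$, and heights are non-negative. So the left side of \eqref{eq:average} is bounded, a contradiction.
\end{proof}

Put $\mu=\min_jh(s_j)$. Call an internal real number \emph{negligible} if it is at most $\varepsilon\mu$ for every ordinary $\varepsilon>0$. By Proposition \ref{prop:northcott}, finite numbers are negligible. The elements of $k$ of negligible height form an algebraically closed subfield $k_0$. It is stable under $\mathcal G$, and no $s_j$ lies in $Z_j(k_0)$.

\begin{proposition}\label{prop:criterion}
In the situation of Proposition \ref{prop:tau}, let $F\subseteq k$ be algebraically closed and stable under the $\tau_t$, with $s_i\notin Z_i(F)$ for all $i\in I$. Let $w$ be a finite tuple from $k$ such that the $\tau_tw$ are algebraic of bounded degree over $F(w)^{ab}$. Then $s_I$ is generic in $Z_I$ over $F(w)$.
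\end{proposition}
\begin{proof}
The field $F'=\ol{F(w)}$ is stable under the $\tau_t$. Suppose that some $s_i$, with $i\in I$, had finite degree $e$ over $F(w)$. Then $\tau_ts_i$ would have degree $e$ over $F(\tau_tw)$, and so bounded degree over $F(w,s_i)^{ab}$. This contradicts Lemma \ref{lem:degree}. Thus $s_i\notin Z_i(F')$ for all $i\in I$.

Suppose the proposition fails. Choose a minimal $I'\subseteq I$ such that the locus $Y$ of $s_{I'}$ over $F'$ is different from $Z_{I'}$. By Lemma \ref{lem:degree}, the degree of $\tau_ts_{I'}$ over $F'(s_{I'})$ is unbounded. Applying $\tau_{-t}$, so is the degree of $s_{I'}$ over $F'(\tau_{-t}s_{I'})$.

The conjugates of $s_{I'}$ over this last field are generic points of $Y$. They lie in the generalised Hecke orbit of $s_{I'}$, because the $T_\alpha$ are defined over $\Qb$. So this orbit contains infinitely many generic points of $Y$. By Theorem \ref{thm:APZ}, one of them, say $y$, lies on a weakly special subvariety of positive dimension contained in $Y$.

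As $y$ is Hodge generic in $Z_{I'}$, that subvariety contains $Z_i\times\{y_{I'\smallsetminus\{i\}}\}$ for some $i\in I'$, by \cite{Mo}. The inclusion $Z_i\times\{y_{I'\smallsetminus\{i\}}\}\subseteq Y$ is a closed condition on $y$ defined over $F'$. Hence $Y=Z_i\times Y'$. By minimality $Y'=Z_{I'\smallsetminus\{i\}}$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:indep}
For every finite tuple $b$ from ${}^*K$, the point $s$ is generic in $Z$ over $k_0(b)$.
\end{proposition}
\begin{proof}
We show by induction on $|J|$ that $s_J$ is generic over $k_0(b)$. Apply Proposition \ref{prop:tau} to $J$ with $C=0$. The point $s_{J\smallsetminus I}$ is generic over $k_0(b)$ by induction. The tuple $w=(b,s_{J\smallsetminus I})$ has a finite orbit under the $\tau_t$, and this orbit is algebraic over $\Qb(w)$. By Proposition \ref{prop:criterion} with $F=k_0$, the point $s_I$ is generic over $k_0(w)$.
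\end{proof}

We call a point of an abelian variety over $k$ \emph{negligible} if its N\'eron-Tate height is negligible. This does not depend on the polarisation. Negligible points form a group containing the internal torsion points. They are preserved by $k$-homomorphisms and by $\mathcal G$.

\begin{lemma}\label{lem:constant}
Let $B_0$ be an abelian variety over $\Qb$ and let $\Xi'\leq B_0(\Qb)$ have finite rank. Let $y\in B_0(k)$ be the sum of an internal element of $\Xi'$ and a negligible point. After enlarging $K$, we have $y\in B_0(k_0(b))$ for a finite tuple $b$ from ${}^*K$.
\end{lemma}
\begin{proof}
The group $\Xi'$ lies at bounded N\'eron-Tate distance from a finitely generated subgroup, which we may assume to be contained in $B_0(K)$. So $y\in B_0({}^*K)+B_0(k_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $(s,y)$ be a generic point of $V$ represented by a sequence in $\Sigma\times\Omega$. In the first case $y\in Y(k_0)$, and in the second Lemma \ref{lem:constant} applies. By Proposition \ref{prop:indep}, $s$ is generic over $\Qb(y)$. So $V$ is the product of the loci of $s$ and $y$.
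\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{lemma}\label{lem:dim}
Let $C$ be an abelian variety over $k$ with no factor defined over $k_0$. Let $P\in C(k)$ be negligible and generate $C$. Then
\[
\trdeg_{k_0}\bigl(k_0\cdot\kappa(C,P)\bigr)\geq\dim C .
\]
\end{lemma}
\begin{proof}
Denote the left side by $d$. We argue by induction on $\dim C$, the case $C=0$ being trivial. After an isogeny, $C$ is principally polarised. Fix an elliptic curve $E$ over $\Qb$. Choose $R\in E^m(k_0)$, generic over $\Qb$, such that $\kappa(C,P)$ already has transcendence degree $d$ over $\Qb(R)$.

Let $W$ be the locus over $\Qb$ of a moduli point of $(C\times E^m,(P,R))$. Then $\dim W=d+m$. The point $(P,R)$ is negligible. The height of the moduli point of $C\times E^m$ is not negligible, since this variety is not defined over $k_0$. By Theorem \ref{thm:DGH}, $W$ is degenerate.

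As $C$ and $E^m$ have no common factor, $(P,R)$ generates their product, and every abelian subvariety of the product has the form $C_1\times E_1$. Take the one given by Theorem \ref{thm:Gao}. Let $d'$ be the quantity attached to $(C/C_1,P\bmod C_1)$. The image of $R$ in $E^m/E_1$ is generic over $\Qb$ and has coordinates in $k_0$. Therefore
\[
d'+(m-\dim E_1)<d+m-\dim C_1-\dim E_1 ,
\]
that is, $d'<d-\dim C_1$. This forces $C_1\neq0$. By induction $d'\geq\dim C-\dim C_1$, and the lemma follows.
\end{proof}

We now fix a point
\begin{equation}\label{eq:Q}
Q=\phi(\xi)+e\in B(k),\qquad \xi\in\Xi\text{ internal},\quad e\text{ negligible},
\end{equation}
and a finite tuple $b$ from ${}^*K$. Put $k_1=\ol{k_0(b)}$ and $F_J=\ol{k_1(s_J)}$. Proposition \ref{prop:indep} gives
\begin{equation}\label{eq:inter}
\ol{\Qb(s)}\cap F_J=\ol{\Qb(s_J)}\qquad(J\subseteq J_0).
\end{equation}

\begin{proposition}\label{prop:main}
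Let $q_0:B\to B_1$ be a surjective homomorphism over $\ol{\Qb(s)}$, where $B_1$ has no factor defined over $\Qb$. Then the locus of $q_0(Q)$ over $k_1(s)$ is a torsion translate of an abelian subvariety.
\end{proposition}
\begin{proof}
Suppose not. Divide by the identity component of the stabiliser of the locus. Then pass to a multiple of the point, and project onto the abelian subvariety which it generates. We obtain a surjection $q:B\to C$ such that $C\neq0$ has no factor defined over $\Qb$, the point $P=q(Q)$ generates $C$, and the locus $Y$ of $P$ over $k_1(s)$ has finite stabiliser. By \eqref{eq:inter}, $C$ has no factor defined over $k_1$.

Choose a minimal $J\subseteq J_0$ such that $(C,Y)$ is defined over $F_J$. Then $J\neq\emptyset$, and $Y$ is the locus of $P$ over $F_J$. By \eqref{eq:inter}, $C$ is defined over $\ol{\Qb(s_J)}$. Let $\ell$, $I$, $\tau_t$ and $\iota_t$ be given by Proposition \ref{prop:tau}. The fields $F_J$ and $F=F_{J\smallsetminus I}$ are stable under the $\tau_t$. We will show that $(C,Y)$ is defined over $F$, contradicting the choice of $J$.

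\smallskip
\emph{Step 1: the conjugates of $P$ have finite rank.}
Put $D=\End(C)\otimes\Q$. The formula $t*R=\iota_t(\tau_tR)$ defines a $D$-linear action of $\Z[1/\ell]$ on $C(k)\otimes\Q$. Let $P_t\in C(k)$ represent $t*P$, with $P_0=P$. The locus $Y_t$ of $P_t$ over $F_J$ corresponds to $\tau_tY$ under isogenies, so it has finite stabiliser. By \eqref{eq:Q},
\[
t*P-P=\psi(\tau_t\xi-\xi)+t*q(e)-q(e).
\]
The point $\tau_t\xi-\xi$ is an internal torsion point, because $\Xi_0\subseteq A(K)$. Hence $P_t-P$ is negligible.

Let $T\subseteq\Z[1/\ell]$ be finite and contain $0$. Let $r(T)$ be the dimension of the smallest algebraic subgroup of $C^T$ containing $P_T=(P_t)_{t\in T}$. Let $d(T)$ be the transcendence degree of $P_T$ over $F_J$. A multiple of $(P_t-P)_{t\in T}$ generates an abelian variety of dimension at least $r(T)-\dim C$. Lemma \ref{lem:dim} gives
\begin{equation}\label{eq:rd}
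r(T)-d(T)\leq\dim C+\trdeg_{k_0}F_J<\infty .
\end{equation}

Now add an element $t$ to $T$. Then $r$ increases by $\dim C_t$, where $C_t\leq C$ is the identity component of the kernel of the projection between the two algebraic subgroups. The coset $P_t+C_t$ is defined over $\ol{F_J(P_T)}$, so $d$ increases by at most $\dim C_t$.

If equality holds, this coset is the locus of $P_t$ over $F_J(P_T)$, and so it is contained in $Y_t$. Since $C_t$ is defined over $F_J$ and $P_t$ is generic in $Y_t$, the group $C_t$ then stabilises $Y_t$. Hence $C_t=0$.

Thus $r-d$ never decreases, and it strictly increases whenever $r$ does. By \eqref{eq:rd}, $r$ is bounded. We fix $T$ with $r(T)$ maximal. Then every $t*P$ is a $D$-linear combination of the coordinates of $P_T$.

\smallskip
\emph{Step 2: a point isogenous to all its conjugates.}
Let $R$ be a non-zero multiple of $P_T$ which generates an abelian subvariety $C''\leq C^T$. The coordinates of $t*R$ are $D$-linear combinations of those of $R$, and they satisfy exactly the same $D$-linear relations. Hence $t*R=u_tR$ for a unique unit $u_t$ of $\End(C'')\otimes\Q$. The map $t\mapsto u_t$ is a homomorphism.

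The eigenvalues of $u_t$ have $\ell^n$-th roots of bounded degree over $\Q$ for all $n$. So they are roots of unity of bounded order. We replace $\tau_t$ by $\tau_{mt}$ for a suitable $m\geq1$, which preserves the conclusions of Proposition \ref{prop:tau}. We may then assume that $u_t=\exp(t\nu)$ with $\nu$ nilpotent. Enlarging $m$ to clear denominators, we may assume that each $u_t$ is an $\ell$-quasi-isogeny.

So $u_t^{-1}\iota_t:\tau_tC''\to C''$ is an $\ell$-quasi-isogeny which maps $\tau_tR$ to $R$ modulo torsion. As $F_J$ is stable under $\tau_t$, it matches the connected stabilisers of the loci of these two points over $F_J$.

Let $C'$ be the quotient of $C''$ by the connected stabiliser of the locus of $R$. Let $P'$ be the image of $R$ in $C'$, and let $W$ be its locus over $F_J$. Then $P'$ generates $C'$, and the stabiliser of $W$ has finite order, say $n_0$. We have $\ell$-quasi-isogenies
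\[
f_t:C'\to\tau_tC'\quad\text{with}\quad f_t(P')=\tau_tP'\text{ modulo torsion.}
\]
They are determined by this property, so $f_t^{-1}=\tau_tf_{-t}$.

Since $Y$ has finite stabiliser, the projection $C''\to C$ onto the coordinate $0\in T$ factors through $C'$. It maps $W$ onto a non-zero multiple of $Y$. So it is enough to show that $(C',W)$ is defined over $F$.

\smallskip
\emph{Step 3: the $f_t$ have bounded denominators.}
Let $E_0\subseteq F_J$ be a finite extension of $k_1(s_J)$ over which $C'$, its $3$-torsion points and $W$ are defined. Put $E=E_0(P')$. Let $E_\infty/E$ be the extension cut out by the monodromy action on
\[
T_\ell C'\oplus\bigoplus_{j\in J}L_j\otimes\Z_\ell .
\]
By (M1) and (M3), its Galois group is an $\ell$-adic Lie group with semisimple Lie algebra. The field $E_\infty$ contains the coordinates of every $\tau_ts_J$. Indeed, since $\alpha=\alpha_{t,j}$ preserves $L_j[1/\ell]$, the group $\Gamma_j\cap\alpha\Gamma_j\alpha^{-1}$ contains all elements of $\Gamma_j$ which are trivial modulo a large power of $\ell$.

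The variety $C'$ has no factor defined over $k_1$, and $P'$ generates it. By (M2), the monodromy Lie algebra of the $1$-motive $(C',P')$ is an extension of a semisimple algebra by $V_\ell C'$. It is perfect, because $V_\ell C'$ has no invariants by the theorem of the fixed part. By (M3), it is the Lie algebra of the Galois group over $E$ of the $\ell$-power division points of $P'$.

The radical $V_\ell C'$ vanishes in every semisimple quotient. Hence the Kummer homomorphism of $P'$,
\[
\chi:\Gal(\ol E/E_\infty)\longrightarrow T_\ell C',
\]
has open image. The subgroup $\Theta_t$ of $\Gal(\ol E/E_\infty)$ fixing $\tau_tE_0$ has index at most $[E_0:k_1(s_J)]$. So $\chi(\Theta_t)\supseteq\ell^cT_\ell C'$ for some $c$ independent of $t$.

Choose $n$ such that $\beta=\ell^nf_t$ is an isogeny, and choose $R'$ with $\ell^nR'=P'$. Then
\begin{equation}\label{eq:div}
\tau_tP'=\beta(R')+\zeta\quad\text{with $\zeta$ torsion.}
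\end{equation}
An element $\theta\in\Theta_t$ fixes $\tau_tC'$, $\tau_tW$, $\beta$ and the $\ell$-primary torsion of $\tau_tC'$. By \eqref{eq:div}, the point $\eta=\theta(\tau_tP')-\tau_tP'$ is torsion. Its $\ell$-primary part is the class of $f_t\chi(\theta)$ in $V_\ell(\tau_tC')/T_\ell(\tau_tC')$.

We have $\tau_tP'+\eta\in\tau_tW$. The point $\tau_tP'$ is generic in $\tau_tW$ over $F_J$, and $\eta$ is defined over $F_J$. So $\eta$ stabilises $\tau_tW$, and $n_0\eta=0$. We conclude that $n_0\ell^cf_t$ is an isogeny for every $t$. Since $f_t^{-1}=\tau_tf_{-t}$, so is $n_0\ell^cf_t^{-1}$.

\smallskip
\emph{Step 4: descent to $F$.}
By Proposition \ref{prop:indep}, $s_i\notin Z_i(F)$ for $i\in I$. Note also that if $w$ is a tuple from $F_J=\ol{F(s_I)}$ and $s_I$ is generic over $F(w)$, then $w$ has coordinates in $F$. We apply Proposition \ref{prop:criterion} twice.

First let $w$ be a moduli point of $C'$, for some polarisation and level structure. By Step 3, the $\tau_tC'$ are isogenous to $C'$ with bounded degree. So the $\tau_tw$ form a finite set, which is algebraic over $F(w)$. Hence $w$ has coordinates in $F$, and we may assume that $C'$ is defined over $F$. Then the $\tau_tC'$, the $f_t$ and all torsion points are defined over $F$.

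Next let $w$ be the Chow point of $W$. By \eqref{eq:div}, we have $\tau_tW=\beta(W')+\zeta$ for a component $W'$ of $[\ell^n]^{-1}W$. The abelian group $C'[\ell^n]$ permutes these components transitively, and the Galois action over $F(w)$ commutes with it. So the Galois action factors through an abelian group, and $\tau_tw$ has coordinates in $F(w)^{ab}$. Hence $w$ has coordinates in $F$. Thus $(C',W)$ is defined over $F$, which is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Q$ be a generic point of $V$ represented by a sequence in $\Sigma_H$, and put $s=\pi(Q)$. In case (2), choose the sequence so that $\delta$ tends to $0$. Then $Q$ has the form \eqref{eq:Q}, with $\hat h(e)$ finite in case (1) and infinitesimal in case (2). We have already seen that $\pi(V)=Z_0$ is weakly special.

Choose an isogeny $\lambda:B_0\times B_1\to B$ over $\ol{\Qb(s)}$, where $B_0$ is defined over $\Qb$ and $B_1$ has no factor defined over $\Qb$. Write $Q=\lambda(Q_0,Q_1)$. There are $n\geq1$ and surjections $q_i:B\to B_i$ with $nQ_i=q_i(Q)$ for $i=0,1$.

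The groups $f(\Xi)$, for $f\in\Hom(A,B_0)$, generate a group $\Xi'$ of finite rank. The point $nQ_0$ is the sum of $q_0(e)$ and an internal element of $\Xi'$. By Lemma \ref{lem:constant}, we can choose $K$ and $b$ so that $Q_0\in B_0(k_1)$.

Let $Y$ be the locus of $Q_0$ over $\Qb$. By Proposition \ref{prop:indep}, it is also the locus of $Q_0$ over $\Qb(s)$. By Proposition \ref{prop:main}, the locus of $Q_1$ over $k_1(s)$ is a torsion translate $Y_1$ of an abelian subvariety. Since $Y_1$ is defined over $\ol{\Qb(s)}$, it is also the locus of $Q_1$ over $\Qb(s,Q_0)$.

So the locus of $Q$ over $\Qb(s)$ is $\lambda(Y\times Y_1)$. This is a component of the geometric generic fibre of $V$, which proves (1). In case (2), Theorem \ref{thm:PZ} applies to $[n]Y$ and $\Xi'$. So $Y$ is a translate of an abelian subvariety, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
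Suppose the theorem fails. Then $V$ has a generic point $Q$ represented by points $Q^{(n)}$ above $\Sigma$ with $\delta(Q^{(n)})<h(\pi(Q^{(n)}))/n$. Put $s=\pi(Q)$. By hypothesis $J_0$ has a single element $j$. Since $s$ is algebraic over $\Qb(s_j)$, the ratio $h(s)/\mu$ is finite. Hence $Q$ has the form \eqref{eq:Q}. The proof of Theorem \ref{thm:A}(1) used only that $e$ is negligible. It shows that $V$ is generically special, a contradiction.
\end{proof}

\section{Relation to earlier work and to the hybrid conjecture}\label{sec:rel}

The closest earlier results on thickened groups concern curves in the product of a modular or Shimura curve and a fixed abelian variety. Buium and Poonen \cite{BP} treat special points and Baldi \cite{Ba} treats isogeny classes, both by equidistribution. For points lying exactly on the orbit, Theorem \ref{thm:A}(2) is contained in Richard's theorem \cite{R}, which builds on work of Gao and Dill and needs no restriction on the primes. Generically special subvarieties were introduced in \cite{GH1} for the geometric Bogomolov conjecture.

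Several of our tools have earlier sources. Raising a Galois element to a large power of $\ell$, so that it moves a point by a bounded amount, is Boxall's idea \cite{Bo}. Unipotent limits of conjugated Galois images occur in the study of $S$-Hecke orbits in \cite{RY-S}. Comparing Galois conjugates with Hecke translates goes back to Edixhoven and Yafaev \cite{EY}. The induction in Lemma \ref{lem:dim} is modelled on the way Gao and Habegger use degeneracy for relative Manin-Mumford \cite{GH2}. Fields of elements of negligible height are familiar from the globally valued fields of Ben Yaacov and Hrushovski.

The analogy of \cite[\S9]{RY} suggests that Theorem \ref{thm:A}(2) should hold for a whole mixed hybrid orbit. We have not proved this. The finiteness of $S$ enters through Lemma \ref{lem:unbounded} and Proposition \ref{prop:tau}. For isogenies of growing prime degree, or for special points with varying CM fields, distinct Galois conjugates need not be related by Hecke correspondences of bounded degree. The group $(\tau_t)$ is then not available.

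\end{document}
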